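\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem*{SC}{Small Cancellation Theorem}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[On subgroups of free Burnside groups]
{On subgroups of free Burnside groups of large even exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F50, 20E07, 20F06, 20F67}

\begin{abstract}
We prove that, for $m \ge 2$ and $n \gg 1$, all finite subgroups of the free
Burnside group $B(m,n)$ embed in direct products of dihedral groups if and only
if $n$ is odd or divisible by $8$. For $n \gg 1$ divisible by $8$, we also solve
the word problem in $B(m,n)$. For these $n$ we find a subgroup
$H \cong B(\infty,n)$ of $B(2,n)$ such that the normal closure in $B(2,n)$ of a
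normal subgroup $N$ of $H$ meets $H$ in $N$ whenever $H/N$ satisfies two
conditions on its finite $2$-subgroups.
\end{abstract}
\maketitle

A group has {\em exponent} $n$ if it satisfies the identity $x^n=1$. The
{\em free Burnside group} $B(m,n)$ is the free group of rank $m$ in the class of
such groups, with $m=\infty$ standing for countable rank. What is known about
its subgroups depends on the largest power $n_2$ of $2$ that divides $n$.

For odd $n \ge 665$, all finite subgroups of $B(m,n)$ are cyclic \cite{A75}.
For $n \ge 2^{48}$ divisible by $2^9$, Ivanov \cite{I94} solved the word problem
in $B(m,n)$ and proved that every finite subgroup embeds in some
$D(2n) \times D(2n_2)^l$, where $D(2k)$ is the dihedral group of order $2k$; see
also \cite{IO97}. Lysenok \cite{L96}, \cite{L07} developed a parallel theory for
$n \ge 8000$ divisible by $16$, and Coulon \cite{C18} gave a geometric one for
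large multiples of $128$. Passing to quotients, one deduces that $B(m,n)$ is
infinite for all $m\ge 2$ and all large $n$. This, however, does not describe
$B(m,n)$ itself when $n$ is even and not divisible by $16$. (A treatment without
divisibility conditions was announced by McCammond \cite{M98}. As far as we know,
the proofs for Burnside groups have not appeared.) Since each of the three
theories for even $n$ rests on the description of finite subgroups, one would
like to know for which exponents this description is true.

Even exponents are also the obstacle to extending the embedding theorems known
for odd $n$. A subgroup $H$ of a group $G$ is a {\em $Q$-subgroup} if
$\la N \ra^G \cap H = N$ for all normal subgroups $N$ of $H$. For odd $n \gg 1$,
$Q$-subgroups isomorphic to $B(\infty,n)$ were found by Ol'shanskii and Sapir
\cite{OS02} in some $B(m,n)$, by Sonkin \cite{S03} in $B(2,n)$, and by Ivanov
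\cite{I03} in every noncyclic subgroup of $B(m,n)$. Ivanov noted that
$B(\infty,n)$ embeds in $B(2,n)$ for $n=2^k \gg 1$ and asked whether it embeds
as a $Q$-subgroup.

Our main result determines the large exponents for which finite subgroups have
the classical description.

\begin{Thm}
There is an integer $n_0$ such that the following holds for $2 \le m<\infty$.

$(a)$ If $n \ge n_0$ is divisible by $8$, then every finite subgroup of $B(m,n)$
embeds in $D(2n) \times D(2n_2)^l$ for some $l$, and the word problem in $B(m,n)$
is solvable.

$(b)$ If $n=2n'$ or $n=4n'$, where $n' \ge 3$ is odd, then $B(m,n)$ has a finite
subgroup that embeds in no direct product of dihedral groups. If $n=2n'$, then
$B(m,n)$ contains the wreath product $C_2 \wr C_{n'}$.

In particular, for $n \ge n_0$, all finite subgroups of $B(m,n)$ embed in direct
products of dihedral groups if and only if $n$ is odd or divisible by $8$.
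\end{Thm}

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. When an element $h$ is given, we
put $g_i=g^{h^i}$ and $C[i,k]=\la g_i, \dots, g_k \ra$. Let us say that a group
$K$ of exponent $n$ is {\em of dihedral type} if it has the following two
properties.
\begin{enumerate}
\item[(D1)] Every finite subgroup of $K$ which is an extension of a $2$-group by
a cyclic or dihedral group embeds in a direct power of $D(2n)$.
\item[(D2)] If $g,h \in K$ and $C[0,3]$ is an abelian $2$-group, then $g_2=g_0$.
\end{enumerate}
For odd $n$ these conditions always hold. For even $n$, the class contains the
abelian groups of exponent $n$ and the groups of odd exponent dividing $n$, and
it is closed under subgroups and direct products.

\begin{Thm}
Let $n \ge n_0$ be divisible by $8$. Then $B(\infty,n)$ is of dihedral type, and
$B(2,n)$ contains a subgroup $H \cong B(\infty,n)$ such that
$\la N \ra^{B(2,n)} \cap H=N$ for every normal subgroup $N$ of $H$ with $H/N$ of
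dihedral type. In particular, every countable group of exponent $n$ and of
dihedral type embeds in a $2$-generator group of exponent $n$.
\end{Thm}

Theorem 2 is only a partial answer to Ivanov's question, which remains open for
arbitrary $N$.

The proof of Theorem 1(b) is elementary. For the other statements we follow the
geometric scheme of Delzant and Gromov \cite{DG08} and Coulon \cite{C18}.
Condition (A4) below, the use of central half-turns in Lemmas 6 and 7, and the
passage from Lemma 2 to Lemma 4 are modelled on \cite{C18}. A statement like
Lemma 2 is at the heart of \cite{I94}, \cite{L96} and \cite{L07}, and the relators
(4) play the role of the additional relators of \cite{I03}. What is new is the way
Lemma 2 is obtained. We reduce it to the case of commuting elements and settle
that case by means of a character constructed in Lemma 8. This lemma is the only
place where $n$ has to be divisible by $8$ rather than by $4$.

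Elements of the standard cyclic subgroup of index $2$ in a dihedral group will be
called {\em rotations}, and the other elements {\em reflections}. In every
dihedral group, and hence in every direct product of such groups,
\begin{equation}\label{dih}
[g,g^h]=1 \quad \text{implies} \quad g^{h^2}=g .
\end{equation}
Indeed, a rotation commutes with $h^2$, and for a reflection $g$ the hypothesis
implies that $g^{-1}g^h$ is central of order at most $2$.
\smallskip

{\em Proof of Theorem $1(b)$.}
In this proof an involution is any element $x$ with $x^2=1$. Put $B=B(m,n)$ and
let $a_1, \dots, a_m$ be its free generators.

\begin{Lem}
Let $a,b \in B$ be involutions. There is an element $u \in \la ab \ra$ of odd
order such that $\la a,b^u \ra$ is a $2$-group. If a subgroup $F$ is centralized
by one of $a,b$ and normalized by the other, then $u$ centralizes $F$.
\end{Lem}

{\em Proof.} We have $ab^u=abu^2$ for $u \in \la ab \ra$, so we choose $u$ of odd
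order such that $u^{-2}$ is the odd part of $ab$. Then $u \in \la (ab)^2 \ra$, and
$(ab)^2$ centralizes $F$. \qed
\smallskip

First let $n=2n'$. Let $\pi : B \to C_2 \wr C_{n'}$ send $a_1$ to the generator of
one factor of the base group, $a_2$ to a generator of $C_{n'}$, and the other
$a_i$ to $1$. Put $g=a_1^{n'}$. We show by induction on $k$ that there is $h$ with
$\pi(h)=\pi(a_2)$ such that $C[0,k]$ is abelian. For $k=0$ take $h=a_2$. If
$C[0,k]$ is abelian, then both $g_0$ and $g_{k+1}$ centralize $C[1,k]$. Let $u$ be
given by Lemma 1 for these two involutions. As $B$ has no elements of order $4$,
$g_0$ commutes with $g_{k+1}^u$. Also $\pi(u)=1$, since $\pi(u)$ has odd order and
lies in the base group. Thus $hu$ serves for $k+1$.

For $k=n$ we get a finite elementary abelian $2$-group $V=C[0,n]$ which is
normalized by $h$ and is mapped by $\pi$ onto the base group. The element $h^2$
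has order $n'$. By Maschke's theorem, some $h^2$-invariant subgroup $V_0 \le V$ is
mapped onto the base group isomorphically. Then
$V_0 \la h^2 \ra \cong C_2 \wr C_{n'}$, and this group violates \eqref{dih}.

Now let $n=4n'$, and assume that every finite subgroup of $B$ embeds in a direct
product of dihedral groups. Since $B$ has no elements of order $8$, its finite
$2$-subgroups then have class at most $2$. Also, if involutions $a,b$ generate a
$2$-group, then $[a,b]$ is an involution commuting with $a$ and $b$. In this
situation we say that $[a,b]$ is {\em attached to} $a$.

Call a sequence of pairwise commuting involutions $x_0, \dots, x_k$
{\em symmetric} if there are involutions $s,t$ with
$$
x_i^s=x_{k-i} \quad (0 \le i \le k), \qquad x_i^t=x_{k+1-i} \quad (1 \le i \le k).
$$
Every symmetric sequence extends to a longer one. Indeed, apply Lemma 1 to
$x_0,t$ and $F=\la x_1, \dots, x_k \ra$, and put $t'=t^u$, $x_{k+1}=x_0^{t'}$. Then
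$x_{k+1}$ commutes with $x_0$ and with $F$, and $x_0, \dots, x_{k+1}$ is symmetric
with respect to $t'$ and $s^{t'}$. Extend the sequence until $k \ge n$. Since
$x_i^{st}=x_{i+1}$ for $i<k$ and $(st)^n=1$, the group $\la x_0, st \ra$ is finite.
By \eqref{dih}, $x_2=x_0$ in every symmetric sequence. This has the following
consequence.
\begin{equation}\label{att}
\parbox{0.85\textwidth}{If $z$ is attached to $a$, an involution $x$ commutes with
$a$, and $\la z,x \ra$ is a $2$-group, then $[z,x]=1$.}
\end{equation}
To see this, let $z=[a,b]$. The sequence $az, a, az^x$ is symmetric with respect
to $x$ and $b^x$, so $z^x=z$.

The kernel $\Phi$ of an epimorphism from the free group $F_m$ onto $C_{n'}$ is
free of rank at least $4$, and $F_m^n \le \Phi^4$. Hence the subgroup
$B_0=\Phi/F_m^n$ of $B$ has an epimorphism $\pi : B_0 \to B(3,4)$. Raising
preimages of the free generators $y_1,y_2,y_3$ of $B(3,4)$ to the power $2n'$, we
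get involutions $t_i \in B_0$ with $\pi(t_i)=y_i^2$. Note that
$[[y_1^2,y_2^2],y_3^2] \ne 1$. Otherwise the squares would generate a subgroup of
class at most $2$ in every group of exponent $4$, whereas this variety is not
solvable by Razmyslov's theorem \cite{R78}.

We will repeatedly replace $t_2$ or $t_3$ by its conjugate under an element
$u \in B_0$ given by Lemma 1. This does not change $\pi(t_2)$ or $\pi(t_3)$. We
begin by making $\la t_1,t_2 \ra$ a $2$-group and putting $z=[t_1,t_2]$. Next we
make $\la z,t_3 \ra$ a $2$-group and put $w=[z,t_3]$. Then we proceed as follows.

(i) Apply Lemma 1 to $t_1,w$ and $F=\la z \ra$, and conjugate $t_3$, hence $w$, by
$u$. By \eqref{att}, $w$ now commutes with $t_1$. Do the same with $t_2,w$ and
$F=\la z,t_1 \ra$. Now $F_0=\la z,w,t_1 \ra$ is abelian and is normalized by $t_2$.

(ii) Apply Lemma 1 to $t_1,t_3$ and $F=\la z,w \ra$, conjugate $t_3$, and put
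$v=[t_1,t_3]$. Then $F_1=\la F_0,v \ra$ is abelian and is normalized by $t_3$, and
$t_3$ commutes with $v$.

(iii) Apply Lemma 1 to $v,t_2$ and $F=F_0$, conjugate $t_2$, and put
$w'=[v,t_2]$. Then $F_2=\la F_1,w' \ra$ is abelian and is normalized by $t_2$.

(iv) Apply Lemma 1 to $w',t_3$ and $F=F_1$, and conjugate $t_3$. Since $w'$ is
attached to $v$, it now commutes with $t_3$ by \eqref{att}. So $t_3$ normalizes
$F_2$.

The group $L=F_2 \la t_2,t_3 \ra$ is finite and contains $t_1,t_2,t_3$. A Sylow
$2$-subgroup of $L$ maps onto $\pi(L)$, which has class at least $3$. This
contradiction proves Theorem 1(b). \qed
\smallskip

{\em Proof of Theorems $1(a)$ and $2$.}
From now on $n$ is divisible by $8$. We first recall the geometric result that we
use.

Let a group $G$ act by isometries on a $\delta'$-hyperbolic length space $X$, and
let $\|g\|$ be the stable translation length of $g$. If $g$ is loxodromic, let
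$E(g)$ be the stabilizer of its pair of endpoints and let $Y_g$ be its
{\em cylinder} \cite{C14}. This is an $E(g)$-invariant path connected set within
Hausdorff distance $O(\delta')$ of a $(1,O(\delta'))$-quasigeodesic line, and its
length metric differs from the metric of $X$ by $O(\delta')$. Assume that all the
groups $E(g)$ are virtually cyclic.

Let $\R$ be a conjugacy invariant set of loxodromic elements $w$ such that
$\la w \ra$ is normal in $E(w)$. Let $\Delta$ be the supremum of the diameters of
the intersections of the $5\delta'$-neighborhoods of $Y_w$ and $Y_{w'}$, where
$w,w' \in \R$ and $\la w \ra \ne \la w' \ra$. The {\em cone} of radius $\rho$ over
$Y_w$ is $Y_w \times [0,\rho]$, with $Y_w \times \{0\}$ collapsed to an {\em apex}
$v$. The distance $t$ between $(y,r)$ and $(y',r')$ is given by
$$
\cosh t=\cosh r \cosh r'-\sinh r \sinh r' \,
\cos \min \{ \pi, \, |y-y'|_{Y_w}/\sinh \rho \}.
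$$
Attach one cone to $X$ along $Y_w \times \{\rho\}$ for each subgroup $\la w \ra$.
The distance in the resulting space $\dot X$ is the infimum of the lengths of
chains whose steps lie in $X$ or in a cone. Apices are at least $2\rho$ apart, the
inclusion $X \to \dot X$ is $1$-Lipschitz, and for $x,x' \in X$
\begin{equation}\label{cmp}
|x-x'|_{\dot X}=t<2\rho \quad \text{implies} \quad |x-x'|_X \le \pi \sinh (t/2).
\end{equation}
Put $\Gamma=\la \R \ra$, $\bar G=G/\Gamma$, $\bar X=\dot X/\Gamma$, and denote
images by bars. The next theorem is due to Delzant and Gromov \cite{DG08}. We
state it in the form given by Coulon, see \cite{C14} and Sect.~4 of \cite{C18}.

\begin{SC}
There are absolute positive constants $\delta_0$, $\delta$, $\Delta_0$, $\rho_0$
with the following property. Suppose that $\rho \ge \rho_0$,
$\delta' \le \delta_0$, $\Delta \le \Delta_0$, and $\|w\| \ge 10\pi \sinh \rho$ for
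all $w \in \R$. Then
\begin{enumerate}
\item[(S1)] $\bar X$ is a $\delta$-hyperbolic length space.
\item[(S2)] If $v$ is the apex over $Y_w$, then the stabilizer of $\bar v$ in
$\bar G$ is $E(w)/\la w \ra$, and the ball $B(\bar v,\rho/2)$ is isometric to
$B(v,\rho/2)/\la w \ra$.
\item[(S3)] If $p \in \dot X$ is at distance at least $\rho/5$ from all apices,
then $B(p,\rho/20)$ projects isometrically onto $B(\bar p,\rho/20)$, and
$|up-p| \ge \rho/5$ for all $u \in \Gamma \setminus \{1\}$.
\end{enumerate}
\end{SC}

We may assume that $\delta \ge 1$. Below, $O(1)$ is a quantity bounded in terms of
$\delta$ alone, and a geodesic is a $(1,\delta)$-quasigeodesic. A set of
isometries {\em $c$-fixes} a point if each of its elements moves the point by at
most $c$. A subgroup is {\em elliptic} if it has bounded orbits, and
{\em elementary} if it is elliptic or virtually cyclic. We use the following
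standard facts about a $\delta$-hyperbolic space, see \cite{CDP90}, \cite{C14}.
\begin{itemize}
\item An elliptic subgroup $O(1)$-fixes some point.
\item A set that $c$-fixes the ends of a geodesic $(c+O(1))$-fixes all its points.
\item If $k\|g\| \le 1$, then $\{g,g^2, \dots, g^k\}$ $O(1)$-fixes some point.
\item An element $g$ fixing both endpoints of a loxodromic element $h$ acts on
$Y_h$, up to an error $O(1)$, as a translation by $\beta(g)$, where $\beta$ is a
homogeneous quasimorphism of defect $O(1)$ and $|\beta(g)|=\|g\|$.
\end{itemize}

Choose $d$ at least ten times larger than each of the finitely many bounds $O(1)$
that occur below, and put
$$
d_1=\pi \sinh 3d, \qquad M=300 d_1, \qquad \rho=\max \{\rho_0, 1000d\}.
$$
Next choose $0<\lambda \le 1/2$ so small that, with
$q=\lceil \lambda^{-2/3} \rceil$,
$$
\lambda \delta \le \delta_0, \qquad \lambda M \le \Delta_0, \qquad
50 \lambda d q \le \Delta_0, \qquad \lambda q^2 \ge 10 \pi \sinh \rho .
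$$
Finally, put $\e=1/\lceil d_1/\lambda \rceil$ and choose $n_0 \ge 665$ with
$\lambda \e n_0 \ge 10\pi \sinh \rho$. Let $n \ge n_0$.

We call an action of $G$ on a $\delta$-hyperbolic length space $X$
{\em admissible} if it has the following properties.
\begin{enumerate}
\item[(A1)] If $g$ has finite order, then $g^n=1$. Otherwise $\|g\| \ge \e$.
\item[(A2)] A finite set that $d$-fixes two points at distance at least $M$
generates an elementary subgroup.
\item[(A3)] If $h$ has infinite order and subgroups $Q$, $Q^h$ lie in one elliptic
subgroup, then $Q$ is a finite $2$-group.
\item[(A4)] If $F$ is a finite normal $2$-subgroup of $L \le G$ and $L/F$ is cyclic
or dihedral, possibly infinite, then some homomorphism $L \to D(2n)^l$ is
injective on $F$.
\item[(A5)] If $g,h \in G$ and $C[0,4]$ is a finite abelian $2$-group, then
$g_2=g_0$.
\end{enumerate}
In Lemmas 2--4 the action is assumed to be admissible.

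\begin{Lem}
If $C[0,10]$ is a finite $2$-group, then it is normalized by $h$.
\end{Lem}

{\em Proof.} By (A4), $C=C[0,10]$ embeds in $D(2n)^l$, so all squares in $C$
commute. Put $U=C[0,6]$. If $y \in U$, then $y_0^2, \dots, y_4^2$ are squares in
$C$, and (A5) gives $y_2^2=y^2$.

We claim that the elements $e_k=g_k^{-1}g_{k+2} \in U$, $0 \le k \le 4$, commute.
Let $\pi : C \to D(2n)$ be a coordinate projection, and define
$\pi' : U \to D(2n)$ by $\pi'(y)=\pi(y_2)$. If $\pi(U)$ has exponent $2$, then the
$\pi(e_k)$ commute. Otherwise choose $u \in U$ with $\pi(u)^2 \ne 1$. Then $\pi(u)$
is a rotation, and $\pi(y)$ is a reflection if and only if
$\pi(y)^2=\pi(yu)^2=1$. Since $\pi'(y)^2=\pi(y)^2$ on $U$, the same condition
characterizes the elements $y$ for which $\pi'(y)$ is a reflection. Hence every
$\pi(e_k)=\pi(g_k)^{-1}\pi'(g_k)$ is a rotation, and the claim follows.

As $e_k=e_0^{h^k}$, property (A5) gives $e_2=e_0$. So $g_4 \in \la g_0,g_2 \ra$, and
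$h$ normalizes $C[0,3]$, which is therefore equal to $C$. \qed

\begin{Lem}
If $h$ has infinite order, then $E(h)$ has a finite normal $2$-subgroup $F$ such
that $E(h)/F$ is infinite cyclic or infinite dihedral.
\end{Lem}

{\em Proof.} Let $E^+$ be the subgroup fixing both endpoints of $h$. Commutators
in $E^+$ $O(1)$-fix every point of $Y_h$. By (A2), finitely generated subgroups of
$[E^+,E^+]$ are elementary, so $\beta$ is a homomorphism on $[E^+,E^+]$. Factoring
out the kernel of this homomorphism, we see that $\beta$ descends to a metabelian
quotient of $E^+$. Hence $\beta$ is a homomorphism on $E^+$. Its image is infinite
cyclic by (A1). Its kernel $F$ is elliptic and is normalized by $h$, so $F$ is a
finite $2$-group by (A3). Elements of $E(h) \setminus E^+$ change the sign of
$\beta$, and the lemma follows. \qed

\begin{Lem}
Let $D \ge d$. If a finite set $S$ $D$-fixes two points at distance at least
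$M+100D$, then $\la S \ra$ is elementary.
\end{Lem}

{\em Proof.} Let $\gamma$ be a geodesic joining the two points. Quadrilaterals are
thin, so at distance more than $3D$ from the ends of $\gamma$ each $s \in S$ acts
on $\gamma$, up to an error $O(1)$, as a translation by some $t(s)$ with
$|t(s)| \le 2D$. Let $\gamma_0$ be the part of $\gamma$ at distance at least $40D$
from its ends. If $|t(s)| \le d/2$ for all $s$, then $S$ $d$-fixes $\gamma_0$ and
(A2) applies.

Otherwise some $h \in S$ has $|t(h)|>d/2$ and so is loxodromic. Let $s \in S$ and
$g=[s,h]$. The elements $g_0, \dots, g_{11}$ $O(1)$-fix $\gamma_0$, so $P=C[0,11]$
is elementary by (A2). It contains $Q=C[0,10]$ and $Q^h$. If $Q$ is a finite
$2$-group, then by Lemma 2 a nontrivial power of $h$ commutes with $g$, and
$g \in E(h)$. Suppose that $Q$ is not a finite $2$-group. By (A3), $P$ is not
elliptic, so $P \le E(y)$ for some $y \in P$ of infinite order. By Lemma 3, $Q$ is
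infinite. Then both $Q$ and $Q^h$ have finite index in $E(y)$, whence $h \in E(y)$,
and again $g \in E(y)=E(h)$. In either case $h^s \in E(h)$, so $s \in E(h)$. Thus
$\la S \ra \le E(h)$, and Lemma 3 applies. \qed
\smallskip

We will construct admissible actions of groups $G_j$ on spaces $X_j$, together
with epimorphisms $G_j \to G_{j+1}$. We start from $G_0=K*F(\A)$, where $F(\A)$ is
free on $\A$, and from a set $\W$ of additional relators. There are two cases.

In {\em Case I}, $K=1$, $\A=\{a_1, \dots, a_m\}$ and $\W$ is empty.

In {\em Case II}, $K$ is a group of exponent $n$ and of dihedral type with a given
sequence of elements $k_1,k_2, \dots$, and $\A=\{a_i,b_i \mid i \ge 0\}$. Put
$$
V_s(a,b)=ab^{sq+1}ab^{sq+2} \cdots ab^{sq+q}, \qquad s=1,2,3,
$$
and let $\W$ consist of the words
\begin{equation}\label{rel}
k_i^{-1}V_1(a_{i-1},b_{i-1}), \quad a_i^{-1}V_2(a_{i-1},b_{i-1}), \quad
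b_i^{-1}V_3(a_{i-1},b_{i-1}), \qquad i \ge 1 .
\end{equation}

Let $X_0$ be the Bass--Serre tree of the graph of groups with one vertex, whose
group is $K$, and with loops labelled by $\A$. Give its edges length $2d$. Edge
stabilizers are trivial, and an element of infinite order has translation length
at least $2d$. A nontrivial elliptic element fixes just one vertex, so the points
that it $d$-fixes form a set of diameter at most $d$. This gives (A1)--(A3). Since
$K$ is malnormal in $G_0$, properties (A4) and (A5) follow from (D1) and (D2).

Suppose that the action of $G=G_j$ on $X=X_j$ is admissible. Consider the elements
$\tau$ of infinite order with $\|\tau\| \le 1$ that generate the translation
subgroup of $E/F$, where $E=E(\tau)$ and $F$ is given by Lemma 3. Let
$\psi : E \to E/F \to D(2n)$ be the natural map with kernel $F\la \tau^n \ra$, and
let $\varphi : E \to D(2n)^l$ be given by (A4). The kernel of $(\psi,\varphi)$
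contains $\tau^n$, lies in $F \la \tau^n \ra$ and meets $F$ trivially. So it equals
$\la \tau^n \ra$. Thus $\la \tau^n \ra$ is normal in $E$ and depends only on $E$, and
\begin{equation}\label{emb}
E/\la \tau^n \ra \ \text{ embeds in } \ D(2n) \times D(2n)^l .
\end{equation}

For $j>0$, let $\R$ be the set of all these powers $\tau^n$. For $j=0$ there are no
such $\tau$, and we let $\R$ consist of the conjugates of the elements of $\W$. We
check that the Small Cancellation Theorem applies to the rescaled space
$\lambda X$.

If $j>0$, then $\lambda \|\tau^n\| \ge \lambda \e n \ge 10\pi \sinh \rho$. The
element $\tau$ $d$-fixes the $5\delta$-neighborhood of $Y_\tau$, so (A2) gives
$\Delta \le \lambda M \le \Delta_0$.

If $j=0$, then any $20q$ consecutive edges of the axis of a word \eqref{rel}
contain a path labelled $a_ib_i^ta_i$ with $q<t \le 4q$. This label determines the
word, the direction, and the position on the axis modulo the period. Since edge
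stabilizers are trivial, $E(w)=\la w \ra$ for $w \in \R$, and distinct axes share
fewer than $20q$ edges. Hence $\Delta \le 50\lambda dq \le \Delta_0$. Also
$\lambda \|w\| \ge \lambda q^2 \ge 10\pi \sinh \rho$.

Let $G_{j+1}=\bar G$ and $X_{j+1}=\bar X$ be obtained from $G$, $\lambda X$ and
$\R$. We have to show that the new action is admissible.

Apices of $\bar X$ that come from $\W$ have trivial stabilizers. For any other apex
$\bar v$, the stabilizer $\bar E_v=E/\la \tau^n \ra$ has a homomorphism
$\psi_v : \bar E_v \to D(2n)$ whose kernel $\bar F_v$ is a finite $2$-group. By
\eqref{emb}, the {\em half-turn} $\bar z_v=\bar \tau^{n/2}$ is a central element of
order $2$ in $\bar E_v$. By (S2), the ball $B(\bar v,\rho/2)$ is, up to an additive
error $O(1)$, a hyperbolic cone of total angle at least $10\pi$. Up to the same
error, $\bar E_v$ acts on it through the usual action of $D(2n)$. We call
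$\bar g \in \bar E_v$ a {\em turn at $\bar v$} if $\psi_v(\bar g)$ is a nontrivial
rotation.

A point of $\dot X$ or $\bar X$ is {\em thick} if it is at distance at least
$\rho/5$ from all apices. Let $p$ be thick and let $\bar g$ move $\bar p$ by at most
$6d$. By (S3), $\bar g$ has a unique preimage $s_p(\bar g) \in G$ that moves $p$ by
less than $\rho/20$, and the two displacements are equal. Uniqueness shows that
$s_p(\bar g \bar g')=s_p(\bar g)s_p(\bar g')$, and that $s_p(\bar g)=s_{p'}(\bar g)$
for $|p-p'| \le 2d$, whenever these expressions are defined. Since apices are
$2\rho$ apart, we also have the following alternative.
\begin{equation}\label{alt}
\parbox{0.85\textwidth}{If $\bar S \subset \bar G$ $2d$-fixes $\bar p$, then either
$\bar S$ fixes an apex, or $p$ is thick and lies within $2d$ of a point $x \in X$.
In the latter case $s_p(\bar S)$ $(d_1/\lambda)$-fixes $x$ in the metric of $X$.}
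\end{equation}
The last assertion follows from \eqref{cmp}.

\begin{Lem}
$(a)$ A turn at $\bar v$ fixes no other apex, and every elliptic subgroup of
$\bar G$ containing it lies in $\bar E_v$.

$(b)$ Elliptic subgroups of $G$ embed in $\bar G$. Their images are exactly the
elliptic subgroups of $\bar G$ that contain no turns.
\end{Lem}

{\em Proof.} Some power of a turn $\bar g$ at $\bar v$ rotates the cone through
between one third and two thirds of its total angle. This power moves a point at
distance $t \le \rho/4$ from $\bar v$ by $2t-O(1)$. If $\la \bar g \ra$ $O(1)$-fixes
a point $\bar p$, then it $O(1)$-fixes a geodesic from $\bar v$ to $\bar p$, and so
$|\bar p-\bar v|=O(1)$. This implies (a).

An elliptic subgroup of $G$ $O(1)$-fixes a point of $X$. Hence it meets $\Gamma$
trivially by (S3), and its image contains no turns by the preceding paragraph.
Conversely, let $\bar P$ be elliptic and contain no turns. We may assume that
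$\bar P \ne 1$. If $\bar P$ fixes an apex $\bar v$, then $\psi_v(\bar P)$ is trivial
or is generated by a reflection, so $\bar P$ is the image of a finite $2$-subgroup
of $E$. Otherwise \eqref{alt} gives an elliptic subgroup $s_p(\bar P)$ with image
$\bar P$. \qed

\begin{Lem}
Let $P,Q$ be elliptic subgroups of $G$ and let $\bar P^{\bar h} \le \bar Q$. Then
there is $u \in G$ such that $P^u \le Q$ and $\bar g^{\bar u}=\bar g^{\bar h}$ for
all $\bar g \in \bar P$. If $P$ is not a finite $2$-group, then $u$ can be chosen
with $\bar u=\bar h$.
\end{Lem}

{\em Proof.} Replacing $Q$ by a conjugate, we may assume that $\bar h=1$. We may
also assume that $P \ne 1$. Let $x,y \in X$ be $O(1)$-fixed by $P,Q$, respectively.
Then $s_x$ is the inverse of $P \to \bar P$, and $s_y(\bar P) \le Q$. The group
$\bar P$ $O(1)$-fixes a geodesic $\bar \gamma$ from $\bar x$ to $\bar y$.

For a thick point $\bar p$ that is $d$-fixed by $\bar P$, the homomorphism
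$s_p : \bar P \to G$ depends on the preimage $p$ only up to conjugation by
$\Gamma$. Call its $\Gamma$-conjugacy class the {\em class at} $\bar p$. The classes
at two such points at distance at most $2d$ agree. In particular, the class is
constant along any part of $\bar \gamma$ that avoids the open balls
$B(\bar v,\rho/4)$.

Suppose that $\bar \gamma$ meets such a ball, and let $\bar p, \bar p'$ be its first
and last points on the sphere of radius $\rho/4$ about $\bar v$. Then $\bar P$ fixes
$\bar v$ and contains no turns, so $P$ is a finite $2$-group. If
$\bar P \le \bar F_v$, then $\bar P$ $O(1)$-fixes the whole sphere, which is
connected, and the classes at $\bar p$ and $\bar p'$ agree. Otherwise
$\psi_v(\bar P)$ is generated by a reflection. The points of the sphere that this
reflection $O(1)$-fixes are $O(1)$-close to one of two antipodal points, so
$\bar p'$ is $O(1)$-close to $\bar p$ or to $\bar z_v \bar p$. As $\bar z_v$
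centralizes $\bar P$, the class at $\bar z_v \bar p$ is obtained from the class at
$\bar p$ by conjugating with a preimage of $\bar z_v$.

Following $\bar \gamma$ to its end, we find that $s_y$ is conjugate to $s_x$ by an
element $u$ whose image centralizes $\bar P$. If $P$ is not a finite $2$-group, then
no ball is met and $u \in \Gamma$. \qed

\begin{Lem}
The action of $\bar G$ on $\bar X$ has properties {\rm (A1)--(A4)}.
\end{Lem}

{\em Proof.} (A1) An element of finite order has order dividing $n$ by Lemma 5 and
\eqref{emb}. Suppose that $\|\bar g\|<\e$, and put $k=1/\e$. The set
$\{\bar g, \dots, \bar g^k\}$ $O(1)$-fixes a point $\bar p$. If it fixes an apex, then
$\bar g$ has finite order. Otherwise put $g=s_p(\bar g)$. Then
$g^k=s_p(\bar g^k)$, and \eqref{alt} gives $\|g\| \le d_1/(\lambda k) \le 1$ in $X$.
So either $g$ has finite order, or $E(g)=E(\tau)$ for some $\tau^n \in \R$. In both
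cases $\bar g$ has finite order.

(A2) Let $\bar S$ $d$-fix two points at distance at least $M$. Then it $2d$-fixes a
geodesic joining them. If $\bar S$ fixes an apex, then $\la \bar S \ra$ is finite.
Otherwise the geodesic consists of thick points. Subdivide it into steps of length
at most $1$ and lift the subdivision points one after another by (S3). The map
$s_p$ on $\bar S$ is the same at all the lifted points. By \eqref{alt}, the set
$S=s_p(\bar S)$ $(d_1/\lambda)$-fixes two points of $X$ whose distance in $X$ is at
least $(M-4d)/\lambda \ge M+100d_1/\lambda$. By Lemma 4, $\la S \ra$ is elementary,
and so is its image.

(A3) Let $\bar Q$ and $\bar Q^{\bar h}$ lie in an elliptic subgroup $\bar P$, and
suppose that $\bar Q$ is not a finite $2$-group. If $\bar P \le \bar E_v$, then both
$\bar Q$ and $\bar Q^{\bar h}$ contain turns at $\bar v$, so $\bar h$ fixes $\bar v$
and has finite order. Otherwise Lemmas 5 and 6 give preimages $Q \le P$ and $h$
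with $P$ elliptic and $Q^h \le P$. Then $h$ has finite order by (A3) for $G$.

(A4) Let $\bar F$ be normal in $\bar L$ as in (A4). If $\bar L$ fixes an apex, use
\eqref{emb}. If not, then $\bar F$ contains no turns, and it is the isomorphic image
of a subgroup $F \le G$. It suffices to extend the isomorphism $\bar F \to F$ to a
homomorphism $\bar L \to G$, for then (A4) for $G$ applies to the image. If
$\bar L$ is finite, such an extension exists by Lemmas 5 and 6. If
$\bar L=\bar F \rtimes \mathbb Z$, it exists by Lemma 6.

In the remaining case $\bar L=\bar L_1 *_{\bar F} \bar L_2$, where $\bar F$ has index
$2$ in $\bar L_1$ and $\bar L_2$, and it is enough to extend the isomorphism to each
$\bar L_i$. If $\bar L_i$ contains no turns, this is again done by Lemmas 5 and 6.
Let $\bar L_i$ contain a turn at $\bar v$. As $\psi_v(\bar F)$ is trivial or is
generated by a reflection, and has index $2$ in $\psi_v(\bar L_i)$, we get
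$\bar L_i \le \bar R \times \la \bar z_v \ra$, where $\bar R=\bar F \bar F_v$. Now
project $\bar L_i$ to $\bar R$, and extend the isomorphism to $\bar R$, which
contains no turns. \qed
\smallskip

To prove (A5), we use all the groups $G_0, \dots, G_{j+1}$ constructed so far.
Finite subgroups embed at each step. Iterating Lemma 6, we obtain the following for
$i \le k \le j+1$.
\begin{equation}\label{fus}
\parbox{0.85\textwidth}{If a homomorphism between finite subgroups of $G_i$ is
induced by a conjugation in $G_k$, then it is induced by a conjugation in $G_i$.}
\end{equation}
The {\em level} of a finite subgroup $P \le G_k$ is the least $i$ such that $P$ is
the image of a finite subgroup $P' \le G_i$. If $i \ge 1$, then $P'$ contains a
turn by Lemma 5, and so it lies in a unique $\bar E_v$. In this case define a
character $\chi_P : P \cong P' \to \{\pm 1\}$ by letting $\chi_P(g)=-1$ exactly
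when $\psi_v(g)$ is a reflection. By \eqref{fus}, $\chi_P$ does not depend on the
choice of $P'$, and the level and the character of a finite subgroup of $G_{k-1}$
agree with those of its image in $G_k$. Clearly $P^x$ has the same level as $P$,
and $\chi_{P^x}(g^x)=\chi_P(g)$.

\begin{Lem}
Let $P \le G_k$ be a finite abelian $2$-group generated by subgroups
$P_1, \dots, P_t$ of the same level $i \ge 1$. Then there is a character of $P$ that
extends all the characters $\chi_{P_s}$.
\end{Lem}

{\em Proof.} We use induction on $k \ge i$. If $k=i$, then all the $P_s$ contain
turns at the same apex by Lemma 5(a), and $\chi_P$ is the required character. Let
$k>i$. If $P$ contains no turns, lift it to $G_{k-1}$ and apply the induction
hypothesis. So assume that $P$ contains a turn at $\bar v$, and write $\psi=\psi_v$.

No $P_s$ contains a turn, so each $\psi(P_s)$ is trivial or is generated by a
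reflection. Since $\psi(P)$ is abelian, it is generated by two reflections $r,r'$
with $rr'=\psi(\bar z_v)$. Let $Q$ be generated by the $P_s$ with
$\psi(P_s) \le \la r \ra$, and let $Q'$ be generated by the other $P_s$. The groups
$Q,Q'$ contain no turns, so they have characters $\chi,\chi'$ as in the lemma. As
$P=QQ'$, it suffices to show that $\chi(b)=\chi'(b)$ for $b \in Q \cap Q'$.

Note that $b \in \bar F_v$. Choose $a \in Q$ with $\psi(a)=r$, and put
$$
\kappa=\bar \tau^{n/8}, \qquad \sigma=\kappa^2, \qquad x=[b,\kappa], \qquad
f=\kappa^a \kappa .
$$
Then $x,f \in \bar F_v$, and $\psi(\sigma)$ conjugates $r'$ to $r$. We claim that the
commutators of $\sigma$, $x$, $f$ with elements of $\bar E_v$ are central in
$\bar E_v$, and that
\begin{equation}\label{key}
[b,\sigma]=[a,x]\,[b,f] .
\end{equation}

By \eqref{emb}, this can be checked in each coordinate $D(2n)$. There $\sigma,x,f$
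are rotations, and we first show that their orders divide $4$. For $\sigma$ this
is clear. If $\kappa$ is a rotation, then $x,f \in \{1,\kappa^2\}$. If $\kappa$ is a
reflection, then $n/8$ is odd, and $x$ and $f=[a,\kappa]$ are $2$-elements of the
commutator subgroup of $D(2n)$, which has order $n/2$. Now if $y$ is a rotation
with $y^4=1$, then $[u,y]$ is the central element $y^2$ when $u$ is a reflection,
and is $1$ when $u$ is a rotation. This proves the first part of the claim.

To check \eqref{key}, first let $\kappa$ be a rotation. If $b$ is a rotation, then
all three commutators are trivial. If $b$ is a reflection, then
$[b,\sigma]=\kappa^4$ and $x=\kappa^2$. Here either $a$ is a reflection, so that
$[a,x]=\kappa^4$ and $f=1$, or $a$ is a rotation, so that $[a,x]=1$, $f=\kappa^2$
and $[b,f]=\kappa^4$.

Next let $\kappa$ be a reflection. Then $\sigma=1$, and we must show that
$[a,[b,\kappa]]=[b,[a,\kappa]]$. Recall that $a$ and $b$ commute. If both are
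rotations, or one of them is central, then both sides are trivial. Otherwise
$a,b$ are reflections that agree modulo the center, and the two sides coincide.
The claim is proved.

Consider the group $R=\la Q, Q^x, Q^f, (Q')^\sigma \ra$. By the claim, it lies in the
product of $P$ and the center of $\bar E_v$, so it is abelian. Since
$\psi(R)=\la r \ra$, it is a finite $2$-group without turns. It is generated by the
corresponding conjugates of the $P_s$, all of level $i$. By the case already
treated, $R$ has a character $\theta$ that extends their characters. Thus
$$
\theta(y)=\theta(y^x)=\theta(y^f)=\chi(y) \quad (y \in Q), \qquad
\theta(y^\sigma)=\chi'(y) \quad (y \in Q').
$$
In particular $\theta([a,x])=\theta([b,f])=1$, and \eqref{key} gives
$\chi'(b)=\theta(b^\sigma)=\theta(b)=\chi(b)$. \qed

\begin{Lem}
Let $\mu=2$ in Case I and $\mu=3$ in Case II. If $g,h \in G_{j+1}$ and
$C[0,\mu+1]$ is a finite abelian $2$-group, then $g_2=g_0$.
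\end{Lem}

{\em Proof.} Let $g \ne 1$, and let $i$ be the level of $P=C[0,\mu]$. Lift $P$ to a
finite subgroup of $G_i$, keeping the notation $g_s$. By \eqref{fus}, there is
$u \in G_i$ with $g_s^u=g_{s+1}$ for $0 \le s<\mu$. If $i=0$, then we are in Case II,
the lift of $P$ and $u$ lie in one conjugate of $K$, and (D2) applies.

Let $i \ge 1$, so that the lift of $P$ lies in some $\bar E_v$ and contains a turn.
If one of the $u$-conjugate subgroups $C[0,\mu-1]$ and $C[1,\mu]$ of this lift
contains a turn, then both contain turns at $\bar v$. Then $u \in \bar E_v$, and
$g_2=g_0$ by \eqref{emb} and \eqref{dih}.

Otherwise $\psi_v$ maps these two subgroups onto groups generated by distinct
reflections. Then $\psi_v(g_1)=\dots=\psi_v(g_{\mu-1})=1$, while $\psi_v(g_0)$ is a
reflection. Hence, in $G_{j+1}$,
$$
\chi_P(g_1)=1, \qquad \chi_{P^h}(g_1)=\chi_P(g_0)=-1 .
$$
This contradicts Lemma 8 for the group $C[0,\mu+1]=PP^h$. \qed
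\smallskip

Lemma 9 gives (A5), so the induction is complete. Let $G_\infty$ be the direct
limit of the groups $G_j$. Each step multiplies translation lengths by at most
$\lambda$, so by (A1) the group $G_\infty$ has exponent $n$. By Lemma 5(b), $K$
embeds in $G_\infty$, and so does every finite subgroup of every $G_j$. Conversely,
each finite subgroup of $G_\infty$ is the image of a finite subgroup of some $G_j$.

In Case I all the relators are $n$th powers, so $G_\infty=B(m,n)$. A nontrivial
finite subgroup has level at least $1$, and therefore embeds in some $\bar E_v$.
Compose the last $l$ coordinates in \eqref{emb} with the epimorphism
$D(2n) \to D(2n_2)$. Its kernel has odd order and $\bar F_v$ is a $2$-group, so we
obtain an embedding of $\bar E_v$ in $D(2n) \times D(2n_2)^l$. This proves the first
assertion of Theorem 1(a), as well as (D1) for $B(m,n)$. Lemma 9 with $\mu=2$ gives
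(D2). Hence all the groups $B(m,n)$, and their union $B(\infty,n)$, are of dihedral
type.

We now solve the word problem in Case I. Let $o$ denote a vertex of $X_0$ and its
images in the $X_j$, and let $|g|$ be the word length of $g$. By induction, every
point of $X_j$ is within $2\rho$ of the orbit of $o$. We claim that there is an
integer $c$ such that $|g| \le c^j |go-o|$ for all $j$ and all $g \in G_j$.

Indeed, the distance in $\dot X$ between points of $X$ is approximated by chains
whose steps either lie in $\lambda X$ or join two points $y,y'$ of a cylinder
$Y_\tau$ through its cone. If such a step through a cone has length $t<2\rho$, then
$|y-y'| \le t\pi \sinh \rho$ in $\lambda X$ by \eqref{cmp}. If $t=2\rho$, then $y$ is
within $n+O(1)$ of $\la \tau^n \ra y'$. So distances in $X/\Gamma$ are at most $c$
times the corresponding distances in $\bar X$, with $c$ independent of $j$. The
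claim follows by induction.

Thus $G_j$ is quasi-isometric to $X_j$, and so it is a hyperbolic group. Every
element $\tau$ used in the construction has a conjugate that moves $o$ by at most
$5\rho$. Therefore $G_j$ is defined by the $n$th powers of some words of length at
most $5\rho c^j$.

Given a word $w$, choose $j$ with $2d\lambda^j|w|<\rho/5$. By (S3), if $w \ne 1$ in
$G_j$, then $w \ne 1$ in all later groups. Consequently, $w \ne 1$ in $B(m,n)$ if and
only if there is a hyperbolic group generated by $a_1, \dots, a_m$ in which
$w \ne 1$ and $u^n=1$ for all words $u$ of length at most $5\rho c^j$. Indeed, such
a group is a quotient of $G_j$. Conversely, if $w \ne 1$ in $B(m,n)$, then $G_k$ is
such a group for large $k$. Finite presentations of hyperbolic groups can be
enumerated together with solutions of their word problems \cite{P96}. Hence the set
of words that are nontrivial in $B(m,n)$ is recursively enumerable. So is the set
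of trivial words, and Theorem 1(a) is proved. The last assertion of Theorem 1
follows from parts (a), (b) and \cite{A75}.

Finally, let $U_0,U_0'$ be the free generators of $B(2,n)$, and for $i \ge 1$ put
$$
W_i=V_1(U_{i-1},U'_{i-1}), \qquad U_i=V_2(U_{i-1},U'_{i-1}), \qquad
U'_i=V_3(U_{i-1},U'_{i-1}).
$$
Let $H=\la W_1,W_2, \dots \ra$. In Case II, consider the homomorphism
$\eta : B(2,n) \to G_\infty$ with $\eta(U_0)=a_0$ and $\eta(U_0')=b_0$. In view of the
relators \eqref{rel}, we have $\eta(W_i)=k_i \in K$ for all $i$. Taking
$K=B(\infty,n)$ with free generators $k_i$, we see that the $W_i$ freely generate
$H \cong B(\infty,n)$. Now take $K=H/N$ of dihedral type and $k_i=W_iN$. Since $K$
embeds in $G_\infty$, we get $\ker \eta \cap H=N$, and hence
$\la N \ra^{B(2,n)} \cap H=N$. Every countable group of exponent $n$ is a quotient of
$H$, so this proves Theorem 2. \qed
\smallskip

We end with what the argument does not give. It yields no explicit value of $n_0$.
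It also needs the conclusion of Lemma 2 to hold in $K$ with a bound that is small
compared with $n$. For $n=2^k$ this fails in the group of unitriangular
$n \times n$ matrices over the field of two elements, which has exponent $n$ and
contains $n-1$ independent commuting involutions $g_0, \dots, g_{n-2}$. So a full
answer to Ivanov's question requires a further idea. Finally, we do not know
whether the word problem in $B(m,n)$ is solvable for the large exponents of
Theorem 1(b).

\end{document}
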